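\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\disp}{\mathbf{d}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\TO}{\mathrm{TOP}/\mathrm{O}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{problem}{Problem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Approximating quasiconformal maps]{Approximating quasiconformal maps by diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $n\ne 4$ every quasiconformal map of the sphere $\Sp^n$ is a limit of uniformly quasiconformal diffeomorphisms. A quasiconformal or bi-Lipschitz map between Riemannian $n$-manifolds has such approximations exactly when it is isotopic to a diffeomorphism. For Euclidean domains the approximation also holds in the Sobolev norm, both for the map and for its inverse.
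\end{abstract}

\maketitle

\section{Introduction}

\subsection{The approximation problem and the statements of the results}
A basic question about any class of weakly differentiable homeomorphisms is whether its members can be approximated by diffeomorphisms without losing the bounds that define the class. Convolution destroys injectivity, so the question is as much topological as it is analytic. For quasiconformal maps it reads as follows.

\begin{problem}\label{problem}
Let $f:\Sp^n\to\Sp^n$ be quasiconformal. Is $f$ a uniform limit of diffeomorphisms that are all $K'$-quasiconformal for one constant $K'$?
\end{problem}

For $n=2$ the answer is yes, as one sees by smoothing the Beltrami coefficient. This fact is the last step in Markovic's proof \cite{markovic} of the Schoen Conjecture for $\Hy^3$. He singles out Problem \ref{problem} in higher dimensions as a hard open problem, and as an obstacle to extending that proof. The Schoen Conjecture in higher dimensions was later proved by Lemm and Markovic \cite{l-m} and by Benoist and Hulin \cite{b-h}, by methods that avoid the problem.

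In dimension three, Kiikka \cite{kiikka} proved that quasiconformal maps between domains can be approximated by diffeomorphisms of controlled dilatation. This builds on the work of Carleson \cite{carleson} and V\"ais\"al\"a \cite{vaisala-pl}, and it rests on the uniqueness of smooth structures in dimension three. For $n\ge 5$ there are two kinds of partial results. The theory of Sullivan \cite{sullivan}, made quantitative by Tukia and V\"ais\"al\"a \cite{t-v-1}, gives approximations which have controlled dilatation but are only locally bi-Lipschitz. The theorems of Connell \cite{connell}, Kirby \cite{kirby} and Kirby and Siebenmann \cite{k-s} (see also M\"uller \cite{muller}) give approximations which are smooth but come with no control of the dilatation.

We show that one can have both properties at once.

\begin{theorem}\label{thm-sphere}
Let $n\ne 4$. There is a constant $K'=K'(n,K)$ such that every $K$-quasiconformal map of $\Sp^n$ is a uniform limit of $K'$-quasiconformal diffeomorphisms.
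\end{theorem}

\begin{remark}
The arguments listed after a constant are the only quantities it depends on. Manifolds are connected, have no boundary and have dimension $n\ge 2$. Their metrics need not be complete. Diffeomorphisms are $C^\infty$ unless we say otherwise. A \emph{gauge} is a positive continuous function.
\end{remark}

Between general manifolds there may be no diffeomorphisms at all, since an exotic sphere is bi-Lipschitz to the round one. The next theorem says that the topological obstruction is the only one. Its constants do not depend on the manifolds, and nothing quantitative is assumed about the isotopy.

\begin{theorem}\label{thm-main}
Let $n\ne 4$. There are constants $K'=K'(n,K)$ and $L'=L'(n,L)$ with the following property. For a $K$-quasiconformal homeomorphism $f:M\to N$ between Riemannian $n$-manifolds, the following are equivalent.
\begin{enumerate}
\item The map $f$ is isotopic, through homeomorphisms, to a diffeomorphism.
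\item For every gauge $\epsilon$ on $M$ there is a $K'$-quasiconformal diffeomorphism $g:M\to N$ such that $d(f(x),g(x))<\epsilon(x)$ for all $x\in M$.
\end{enumerate}
If (1) holds and $f$ is $L$-bi-Lipschitz, then $g$ can be chosen $L'$-bi-Lipschitz.
\end{theorem}

Condition (1) always holds when $n\le 3$, when $M$ is contractible, and when $M=N=\Sp^n$ (see Section \ref{sec-smooth}). Thus Theorem \ref{thm-sphere} is a special case of Theorem \ref{thm-main}.

The Ball--Evans problem \cite{ball}, which comes from nonlinear elasticity, asks for approximation of a Sobolev homeomorphism by diffeomorphisms in the Sobolev norm. In the plane it was solved by Iwaniec, Kovalev and Onninen \cite{i-k-o} and by Hencl and Pratelli \cite{h-p}. Daneri and Pratelli \cite{d-p} approximated a planar bi-Lipschitz map together with its inverse, with uniform bi-Lipschitz bounds. For $n\ge4$ there are counterexamples in $W^{1,p}$ when $p<[n/2]$ (see \cite{h-v}, \cite{c-h-t}). We solve the problem for quasiconformal and for bi-Lipschitz maps in all dimensions other than four. Here $|S|$ is the Lebesgue measure of $S$.

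\begin{theorem}\label{thm-sobolev}
Let $n\ne4$, and let $f:\Omega\to\Omega'$ be a $K$-quasiconformal homeomorphism between domains in $\R^n$ which is isotopic to a diffeomorphism. Let $\epsilon$ be a gauge on $\Omega$ and let $\eta>0$. Then the following holds with $K'=K'(n,K)$.
\begin{enumerate}
\item There is a $K'$-quasiconformal $C^1$ diffeomorphism $g:\Omega\to\Omega'$ with $|g-f|<\epsilon$, such that the set $S=\{g\ne f\}$ satisfies $|S|+|f(S)|<\eta$.
\item There is a $K'$-quasiconformal $C^\infty$ diffeomorphism $g:\Omega\to\Omega'$ with $|g-f|<\epsilon$, such that
$$
\int_\Omega |Dg-Df|^n+\int_{\Omega'}|D(g^{-1})-D(f^{-1})|^n<\eta .
$$
\end{enumerate}
If $f$ is $L$-bi-Lipschitz, then in both statements $g$ can be chosen $L'(n,L)$-bi-Lipschitz, and the exponent $n$ can be replaced by any given $p\in[1,\infty)$.
\end{theorem}

Finally, we return to hyperbolic space. Tukia and V\"ais\"al\"a \cite{t-v-2} proved that every $K$-quasiconformal map of $\Sp^{n-1}$ extends to a bi-Lipschitz homeomorphism of $\Hy^n$, with a constant that depends only on $n$ and $K$. Applying Theorem \ref{thm-main} to this extension, with $\epsilon\equiv1$, gives the following.

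\begin{theorem}\label{thm-hyp}
Let $n\ge5$. Every $K$-quasiconformal map of $\Sp^{n-1}$ extends to an $L(n,K)$-bi-Lipschitz diffeomorphism of $\Hy^n$.
\end{theorem}

\begin{remark}
We do not settle Problem \ref{problem} for $n=4$. The smoothing theory we use fails in that dimension, where the problem is tied to the comparison of quasiconformal and smooth $4$-manifolds begun by Donaldson and Sullivan \cite{d-s}. Also, our constants come from a compactness argument and are not explicit.
\end{remark}

\subsection{A bi-Lipschitz map that cannot be smoothed locally}\label{sec-example}
The following classical example shows what changes in high dimensions. By Milnor \cite{milnor} there is a diffeomorphism $\varphi$ of $\Sp^6$ which does not extend to a diffeomorphism of the closed unit ball. Set
$$
f(x)=|x|\,\varphi\big(x/|x|\big),\qquad x\in\R^7 .
$$
Then $f$ is bi-Lipschitz, and it is a diffeomorphism away from the origin.

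Suppose that a diffeomorphism $g$ of $\R^7$ is very close to $f$ in the $C^1$ sense on the shell $1/2\le|x|\le2$. Then $g^{-1}\circ f$ is $C^1$ close to the identity near $\Sp^6$. A cutoff function produces a diffeomorphism $v$ of $\R^7$ which agrees with $g^{-1}\circ f$ near $\Sp^6$. But then $g\circ v$ extends $\varphi$, which is impossible.

The same argument applies to every concentric shell. So although $f$ has only one singular point, a diffeomorphism that approximates $f$ must differ from it substantially, in the $C^1$ sense, at every distance from that point. In particular, one cannot hope to remove the singularities of a map one small ball at a time.

\subsection{The main ideas}
We do not try to smooth $f$ locally. We start with a diffeomorphism $g_0$ which is very close to $f$ and whose dilatation is completely uncontrolled. We then improve $g_0$ by composing it with diffeomorphisms supported in small balls. The map is a diffeomorphism at every stage, so no obstruction ever has to be computed. The proof has three ingredients.

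\begin{itemize}
\item Edwards and Kirby \cite{e-k} showed that two embeddings which are $C^0$ close to the identity can be glued to each other. For smooth embeddings and smooth gluing this is false. We show that it becomes true after the smooth embeddings are sorted into \emph{finitely many} classes (Theorem \ref{thm-finite}). The reason is that the homotopy groups of $\TO$ are finite.

\item The restrictions of $f$ to small balls, rescaled to unit size, lie in a compact family which depends only on $n$ and $K$.

\item The small balls can be divided into $m=m(n)$ families of disjoint balls. Thus the construction ends after $m$ rounds, however small the balls are.
\end{itemize}

The combination of the last two ingredients is due to Carleson \cite{carleson}, and it was developed in \cite{vaisala-pl}, \cite{t-v-1}, \cite{t-v-2} and \cite{kiikka}. In those papers each local problem is solvable by itself. The new point is that a single global solution, together with finiteness of the local ambiguity, is enough.

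\subsection{A more detailed outline}
We measure a smooth embedding $g$ by
\begin{equation}\label{eq-size}
[g](x)=|Dg(x)|+|Dg(x)^{-1}|+|D^2g(x)| .
\end{equation}
Suppose that, after rescaling, $g$ is $C^0$ close to a member of our compact family, and that $[g]\le A$ near the set $Y$ treated in the previous rounds. Lemma \ref{lemma-local} says that a small change of $g$, made away from $Y$, achieves $[g]\le A'$ on a new ball.

If this were false, there would be a sequence of maps $g_i$ which require larger and larger $A'$. The bound near $Y$ allows us to assume that they all agree there. Infinitely many of them belong to the same class. Each of these can then be changed to agree on the new ball with one fixed member of that class, and a fixed smooth embedding has $[g]$ bounded on compact sets. This is a contradiction.

It is essential that the required $C^0$ closeness does not depend on $A$. We can therefore choose the $C^0$ tolerances first, going backwards from the last round. The derivative bounds are then found going forwards from the first round.

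For Theorem \ref{thm-sobolev} we choose $g_0$ to be affine on disjoint balls that fill most of $\Omega$, and we do not touch these balls afterwards. The idea of using affine maps near points of differentiability, and only a uniform bound elsewhere, appears in \cite{d-p}.

\subsection{Organization of the paper}
Section 2 collects the results we quote. In Section 3 we state the finiteness theorem and deduce the local estimate from it. Theorem \ref{thm-main} is proved in Section 4 and Theorem \ref{thm-sobolev} in Section 5. The finiteness theorem is proved in Section 6, using only Section 2.

\section{Preliminaries}

\subsection{Quasiconformal and bi-Lipschitz maps}\label{sec-qc}
We write $\B(a)$ for the open ball of radius $a$ about the origin of $\R^n$, and $Y^t$ for the open $t$-neighborhood of a set $Y\subset\R^n$. An \emph{embedding} is a continuous injective map from an open subset of $\R^n$ into $\R^n$. It is a \emph{smooth embedding} if it is a diffeomorphism onto its image. Linear maps carry the operator norm.

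A homeomorphism $f$ between Riemannian $n$-manifolds is $K$-quasiconformal if it belongs to $W^{1,n}_{\mathrm{loc}}$ and
$$
|Df|^n\le K|\det Df|
$$
almost everywhere. It is $L$-bi-Lipschitz if $f$ and $f^{-1}$ are $L$-Lipschitz for the Riemannian distances (for a domain in $\R^n$ this is the path metric). An $L$-bi-Lipschitz map is $L^{2n-2}$-quasiconformal.

The following facts can be found in \cite{vaisala}. A $K$-quasiconformal map is differentiable almost everywhere, with invertible derivative. It satisfies $|f(S)|=\int_S|\det Df|$ for measurable $S$, and its inverse is $K^{n-1}$-quasiconformal. Moreover, the family defined next is compact for locally uniform convergence.

\begin{definition}
By $\F=\F(n,K)$ we denote the family of all $2^nK$-quasiconformal embeddings $F:\B(100)\to\R^n$ with $F(0)=0$ and $|F(e_1)|=1$.
\end{definition}

By compactness there is a constant $\Lambda_0=\Lambda_0(n,K)$ such that
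\begin{equation}\label{eq-compact}
\Lambda_0^{-1}\le|F(u)-F(v)|\le\Lambda_0
\end{equation}
whenever $F\in\F$, $u,v\in\B(50)$ and $|u-v|\ge1/2$.

\subsection{Embeddings close to the identity}\label{sec-close}
For an embedding $p$ we let
$$
\disp(p)=\sup_x|p(x)-x| .
$$
If $p$ is defined on $\B(a)$ and $\disp(p)\le\delta$, then its image contains $\B(a-\delta)$, by Brouwer's fixed point theorem. Suppose that $F_i\to F$ in $\F$. Applying this observation to $F^{-1}\circ F_i$, we see that on any compact subset of $\B(100)$ the maps $F_i^{-1}\circ F_j$ are defined for large $i,j$, and tend uniformly to the identity as $i,j\to\infty$.

We use Theorem 5.1 of Edwards and Kirby \cite{e-k} in the following form.

\begin{theorem}\label{thm-ek}
Let $U\subset\R^n$ be open and $C\subset U$ compact. Let $Y\subset\R^n$ be closed (possibly empty), and let $V$ be a neighborhood of $Y$. For every $\epsilon>0$ there is $\delta>0$ with the following property. If $p:U\to\R^n$ is an embedding with $\disp(p)\le\delta$ and $p=\id$ on $U\cap V$, then there is a homeomorphism $P$ of $\R^n$ such that
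$$
\disp(P)\le\epsilon,\qquad P=p\ \text{ on } C,\qquad P=\id\ \text{ on } Y\cup(\R^n\setminus U).
$$
\end{theorem}

Their theorem deforms $p$, inside a compact subset of $U$, to an embedding $p'$ which is close to the identity and equal to it on $C\cup(Y\cap U)$. One takes $P=p\circ(p')^{-1}$, extended by the identity.

We also use the theorem of \v{C}ernavski\u{\i} \cite{cernavskii}. It provides a gauge $\epsilon$ on any Riemannian manifold $M$ such that every homeomorphism $h$ of $M$ with $d(h(x),x)<\epsilon(x)$ for all $x$ is isotopic to the identity.

\subsection{Smooth structures}\label{sec-smooth}
Let $M$ be a Riemannian $n$-manifold with smooth structure $\Sigma_M$. Let $Z\subset M$ be a closed polyhedron, that is, a subcomplex (possibly empty) of a smooth triangulation. By $\St(M,Z)$ we denote the set of smooth structures on the topological manifold $M$ which agree with $\Sigma_M$ near $Z$. Two of them are \emph{concordant rel $Z$} if they are the two ends of a smooth structure on $M\times[0,1]$ which is the standard product structure near $Z\times[0,1]$.

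\begin{definition}
For $\Sigma,\Sigma'\in\St(M,Z)$ we write $\Sigma\sim_Z\Sigma'$ if for every gauge $\epsilon$ there is a diffeomorphism $k:(M,\Sigma)\to(M,\Sigma')$ such that $k=\id$ on $Z$ and $d(k(x),x)<\epsilon(x)$ for all $x\in M$.
\end{definition}

The next theorem contains everything we need from smoothing theory.

\begin{theorem}\label{thm-ks}
With this notation, the following holds.
\begin{enumerate}
\item If $n\le3$, then $\Sigma\sim_Z\Sigma'$ for all $\Sigma,\Sigma'\in\St(M,Z)$.
\item If $n\ge5$ and $\Sigma,\Sigma'$ are concordant rel $Z$, then $\Sigma\sim_Z\Sigma'$.
\item If $n\ge5$, the concordance classes rel $Z$ correspond bijectively to the homotopy classes of maps $(M,Z)\to(\TO,*)$. The structure $\Sigma_M$ corresponds to the constant map, and the bijection is compatible with forgetting $Z$.
\item The space $\TO$ is simply connected, and all its homotopy groups are finite.
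\end{enumerate}
\end{theorem}

Part (1) is the relative uniqueness of smooth structures in low dimensions, due to Moise \cite{moise} and Munkres \cite{munkres} (see also \cite{hamilton} and \cite[Essay V, \S5]{k-s}). Part (2) is the theorem that concordance implies isotopy \cite[Essay I, Theorem 4.1]{k-s}. Part (3) is the classification theorem \cite[Essay IV, \S10]{k-s}. As for (4), the group $\pi_i(\TO)$ vanishes for $i\le2$ and for $i=4$, has order two for $i=3$, and is the group of homotopy $i$-spheres for $i\ge5$ \cite[Essay V, \S5]{k-s}. The last group is finite by Kervaire and Milnor \cite{k-m}.

\begin{lemma}\label{lemma-start}
Let $n\ne4$, and let $Z\subset M$ be a locally finite union (possibly empty) of disjoint smooth closed $n$-balls. Suppose that a homeomorphism $f:M\to N$ is isotopic to a diffeomorphism and is a local diffeomorphism near $Z$. Then for every gauge $\epsilon$ there is a homeomorphism $k$ of $M$ such that $f\circ k$ is a diffeomorphism, $k=\id$ on $Z$, and $d(k(x),x)<\epsilon(x)$ for all $x$.
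\end{lemma}

\begin{proof}
We need to show that $\Sigma_M\sim_Z f^*\Sigma_N$. By Theorem \ref{thm-ks}(1) we may assume $n\ge5$. Let $c:(M,Z)\to(\TO,*)$ classify $f^*\Sigma_N$.

The isotopy defines a homeomorphism $M\times[0,1]\to N\times[0,1]$. Pulling back the product structure gives a concordance (not rel $Z$) between $f^*\Sigma_N$ and $\Sigma_M$. So $c$ is homotopic to the constant map $*$. On each ball of $Z$, this homotopy is a loop in the space of maps from the ball to $\TO$, and that space is simply connected. By the homotopy extension property we can make the homotopy stationary on $Z$. The lemma now follows from parts (3) and (2) of Theorem \ref{thm-ks}.
\end{proof}

\begin{remark}
If $n\le3$, or if $n\ge5$ and $M$ is contractible, then Theorem \ref{thm-ks} gives $\Sigma_M\sim_\emptyset f^*\Sigma_N$ for every homeomorphism $f:M\to N$. By \v{C}ernavski\u{\i}'s theorem, $f$ is then isotopic to a diffeomorphism. For $n\ge5$, every homeomorphism of $\Sp^n$ is isotopic to an orthogonal map, by Kirby's stable homeomorphism theorem \cite{kirby}. These are the three cases listed after Theorem \ref{thm-main}.
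\end{remark}

\section{Finiteness and the local estimate}
From now on $n\ne4$.

\subsection{The finiteness theorem}
The following is our smooth substitute for Theorem \ref{thm-ek}. Its proof is postponed to the last section.

\begin{theorem}\label{thm-finite}
Let $Q\subset\R^n$ be compact (possibly empty) and let $s,\epsilon>0$. There is $\delta=\delta(n,Q,s,\epsilon)>0$ with the following property. The set of all smooth embeddings $p:\B(6)\to\R^n$ such that
$$
\disp(p)\le\delta,\qquad p=\id\ \text{ on } Q^{3s}\cap\B(6),
$$
can be divided into finitely many classes so that, for any $p,p'$ in the same class, there is a diffeomorphism $w$ of $\R^n$ satisfying
\begin{enumerate}
\item $\disp(w)\le\epsilon$,
\item $w=\id$ on $Q^s$ and outside $\B(6)$,
\item $w\circ p'=p$ on $\B(3)$.
\end{enumerate}
\end{theorem}

\subsection{From finiteness to uniform bounds}
Recall the quantity $[g]$ from (\ref{eq-size}). By the chain rule, bounds for $[g]$ and $[g']$ give bounds for $[g\circ g']$ and $[g^{-1}]$ at the corresponding points.

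\begin{lemma}\label{lemma-local}
Let $0<\epsilon,t\le1/2$. There is $\delta=\delta(n,\epsilon,t)\in(0,\epsilon)$, and for every $A\ge1$ there is $A'=A'(n,K,\epsilon,t,A)$, with the following property. Suppose that
\begin{itemize}
\item $F\in\F$, and $h:\B(9)\to\R^n$ is an embedding with $\disp(h)\le\delta$,
\item $g=F\circ h$ is a smooth embedding,
\item $Y\subset\B(7)$ is a set such that $[g]\le A$ on $Y^t$.
\end{itemize}
Then there is a diffeomorphism $W$ of $\R^n$ such that $\disp(W)\le\epsilon$, $W=\id$ on $Y$ and outside $\B(7)$, and
$$
[g\circ W]\le A'\quad\text{on }\B(2).
$$
\end{lemma}

\begin{proof}
Let $s=t/6$ and fix a tiling of $\R^n$ by closed cubes of diameter $s$. For $Y\subset\B(7)$, let $Q(Y)$ be the union of the cubes that meet $Y$. Then $Y\subset Q(Y)$ and $Q(Y)^{5s}\subset Y^t\subset\B(8)$. Only finitely many sets occur as $Q(Y)$. Let $\delta_1$ be the smallest of the constants $\delta(n,Q,s,\epsilon/3)$ that Theorem \ref{thm-finite} assigns to them, and set
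$$
\delta=\tfrac1{10}\min\{\delta_1,s,\epsilon\}.
$$

Fix $K$ and $A$, and suppose that no $A'$ works. Then for each integer $i\ge1$ there are $F_i,h_i,Y_i$ and $g_i=F_i\circ h_i$ which satisfy the hypotheses, and for which the conclusion fails with $A'=i$. The maps $g_i$ are uniformly bounded. After restricting $i$ to an infinite set, we may assume that $Q(Y_i)=Q$ does not depend on $i$ and that $F_i$ converges in $\F$. Since $[g_i]\le A$ on $Q^{5s}$, we may also assume that $g_i$ converges in $C^1$ on compact subsets of $Q^{5s}$.

\vskip .3cm
We first make the maps agree near $Q$. By Section \ref{sec-close}, for large $i,j$ the smooth embedding
$$
u_{ij}=g_i^{-1}\circ g_j=h_i^{-1}\circ(F_i^{-1}\circ F_j)\circ h_j
$$
is defined on $\B(8)$ and satisfies $\disp(u_{ij})\le3\delta$ there.

Near $Q$ we can say more. By the inverse function theorem and the bound $[g_i]\le A$, there is $\rho>0$, independent of $i$, with this property: if $x\in Q^{4s}$ and $|y-g_i(x)|<\rho$, then $y$ is in the image of $g_i$ and
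$$
|g_i^{-1}(y)-x|\le2A|y-g_i(x)| .
$$
Taking $y=g_j(x)$, we find that $u_{ij}\to\id$ uniformly on $Q^{4s}$ as $i,j\to\infty$. From
$$
Du_{ij}=(Dg_i\circ u_{ij})^{-1}Dg_j
$$
it then follows that $Du_{ij}\to I$ uniformly on $Q^{4s}$, and that $D^2u_{ij}$ is uniformly bounded there.

Let $\chi:\R^n\to[0,1]$ be smooth, equal to $1$ on $Q^{3s}$, and compactly supported in $Q^{4s}$. Fix an index $a$, and for $i\ge a$ set
$$
v_i=\id+\chi\cdot(u_{ia}-\id).
$$
If $a$ is large enough, then $\disp(v_i)\le\delta$ and $|Dv_i-I|\le1/2$ for all $i\ge a$. So $v_i$ is a diffeomorphism of $\R^n$, and
\begin{equation}\label{eq-v}
\sup_{i\ge a}\ \sup_{\R^n}\,[v_i^{-1}]<\infty .
\end{equation}
Let $p_i$ be the restriction of $v_i^{-1}\circ u_{ia}$ to $\B(6)$. This is a smooth embedding with $\disp(p_i)\le4\delta\le\delta_1$. It is the identity on $Q^{3s}\cap\B(6)$, and
\begin{equation}\label{eq-p}
g_i\circ v_i\circ p_i=g_a\quad\text{on }\B(6).
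\end{equation}

\vskip .3cm
Now we use finiteness. By Theorem \ref{thm-finite} there is an index $b$ such that infinitely many $p_i$ belong to the class of $p_b$. For these $i$ there are diffeomorphisms $w_i$ with $\disp(w_i)\le\epsilon/3$, equal to the identity on $Q^s$ and outside $\B(6)$, such that $w_i\circ p_b=p_i$ on $\B(3)$. Set
$$
W_i=v_i\circ w_i\circ v_i^{-1}.
$$
Then $\disp(W_i)\le2\delta+\epsilon/3\le\epsilon$. Since $\disp(v_i^{-1})\le\delta<s$, the map $W_i$ is the identity on $Q\supset Y_i$ and outside $\B(7)$.

We have $v_i^{-1}(\B(2))\subset\overline{\B(5/2)}\subset p_b(\B(3))$. Hence (\ref{eq-p}) gives
$$
g_i\circ W_i=g_i\circ v_i\circ p_i\circ p_b^{-1}\circ v_i^{-1}=(g_a\circ p_b^{-1})\circ v_i^{-1}\quad\text{on }\B(2).
$$
The map $g_a\circ p_b^{-1}$ is a smooth embedding of a neighborhood of $\overline{\B(5/2)}$, and it does not depend on $i$. Together with (\ref{eq-v}), this bounds $[g_i\circ W_i]$ on $\B(2)$ independently of $i$. For large $i$ this contradicts the choice of $g_i$.
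\end{proof}

\section{Proof of Theorem \ref{thm-main}}
If (2) holds, then for a suitable gauge the map $f^{-1}\circ g$ is isotopic to the identity, by \v{C}ernavski\u{\i}'s theorem. So (2) implies (1). The rest of this section proves the converse. We fix a $K$-quasiconformal homeomorphism $f:M\to N$.

\subsection{Scales and charts}
Let $\kappa=10^{-4}$. A \emph{scale} is a positive $\kappa$-Lipschitz function $r$ on $M$. Below every gauge $r_0$ there is a scale, for instance
$$
r(x)=\inf_{y\in M}\big(r_0(y)+\kappa\, d(x,y)\big).
$$
Given a scale $r$, we write $B_x(a)$ for the open ball of radius $a\,r(x)$ about $x$. Note that $|r(y)/r(x)-1|\le1/100$ for $y\in B_x(100)$.

For each $x\in M$, identify $T_xM$ and $T_{f(x)}N$ isometrically with $\R^n$, and set
$$
\phi_x(u)=\exp_x(r(x)u),\qquad \ell(x)=d\big(f(x),f(\phi_x(e_1))\big),
$$
$$
\psi_x=\frac1{\ell(x)}\exp_{f(x)}^{-1},\qquad f_x=\psi_x\circ f\circ\phi_x .
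$$

\begin{lemma}\label{lemma-charts}
There is a constant $\Lambda=\Lambda(n,K)$, and a gauge $r_0$ depending on $f$, such that the following holds for every scale $r\le r_0$ and all $x,y\in M$.
\begin{enumerate}
\item The map $\phi_x:\B(100)\to B_x(100)$ is a diffeomorphism, and $\psi_x$ is a smooth chart on $f(B_x(100))$. They multiply distances by $r(x)$ and by $1/\ell(x)$ respectively, up to a factor of at most $1.1$.
\item $f_x\in\F$.
\item If $B_x(10)$ meets $B_y(10)$, then $[\phi_x^{-1}\circ\phi_y]\le\Lambda$ on $\B(10)$, and $[\psi_x\circ\psi_y^{-1}]\le\Lambda$ on $f_y(\B(10))$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to check each statement for $x$ in a compact set and for all sufficiently small values of $r(x)$. Statement (1) follows from the basic properties of normal coordinates and the continuity of $f$. It implies (2).

In (3) we have $y\in B_x(21)$ and $B_y(10)\subset B_x(32)$. Apply (\ref{eq-compact}) to $f_x$ at the points $\phi_x^{-1}(y)$ and $\phi_x^{-1}(\phi_y(e_1))$. This gives
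$$
(2\Lambda_0)^{-1}\le\ell(y)/\ell(x)\le2\Lambda_0 .
$$
Together with (1), it bounds the first derivatives of both transition maps and of their inverses in terms of $n$ and $K$. Before rescaling, the transition maps between nearby normal charts have second derivatives bounded by a constant that depends on the compact set. Rescaling multiplies these derivatives by $r(y)^2/r(x)$ and by $\ell(y)^2/\ell(x)$ respectively. So they are at most $1$ when $r(x)$ is small.
\end{proof}

Given the gauge $\epsilon$ of Theorem \ref{thm-main}, we decrease $r_0$ so that
\begin{equation}\label{eq-gauge}
d(x,x')\le r_0(x)\quad\Longrightarrow\quad d(f(x),f(x'))<\epsilon(x).
\end{equation}
For the rest of this section $r\le r_0$ is an arbitrary scale.

\subsection{Close and regular diffeomorphisms}

\begin{definition}
Let $0<\delta\le1/10$. A diffeomorphism $g:M\to N$ is \emph{$\delta$-close} if the homeomorphism $h=f^{-1}\circ g$ satisfies $d(h(y),y)\le\delta\, r(y)$ for all $y\in M$.
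\end{definition}

For such $g$, the maps $g_x=\psi_x\circ g\circ\phi_x$ and $h_x=\phi_x^{-1}\circ h\circ\phi_x$ are defined on $\B(90)$, and
\begin{equation}\label{eq-chart}
g_x=f_x\circ h_x,\qquad \disp(h_x)\le2\delta .
\end{equation}

\begin{definition}
A $\delta$-close diffeomorphism $g$ is \emph{$A$-regular} on a set $Y\subset M$ if $[g_x]\le A$ on $\B(9)\cap\phi_x^{-1}(Y)$ for every $x\in M$.
\end{definition}

Regularity can be tested in a single chart. Indeed, by Lemma \ref{lemma-charts}(3) and the chain rule, for any one point $x$ we have
\begin{equation}\label{eq-one-chart}
[g_x]\le A\ \text{ on }\B(2)\quad\Longrightarrow\quad g\text{ is $C(n,K,A)$-regular on }B_x(2).
\end{equation}

\subsection{The main lemma}
The set $X_0$ in the next lemma is needed only in Section 5.

\begin{lemma}\label{lemma-main}
There is $\delta_0=\delta_0(n)\in(0,1/10]$, and for every $A_0\ge1$ there is $A=A(n,K,A_0)$, with the following property. Let $X_0\subset M$ be any set, possibly empty. Let $g_0:M\to N$ be a $\delta_0$-close diffeomorphism which is $A_0$-regular on $\bigcup_{x\in X_0}B_x(2)$. Then there is a $\frac1{10}$-close diffeomorphism $g:M\to N$ which is $A$-regular on $M$ and agrees with $g_0$ on $X_0$.
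\end{lemma}

\begin{proof}
Choose a maximal set $X\subset M$ such that the balls $B_x(1/3)$, $x\in X$, are disjoint. Then the balls $B_x(1)$, $x\in X$, cover $M$. For $x\in X$, the points $y\in X$ such that $B_y(10)$ meets $B_x(10)$ correspond under $\phi_x$ to a $\frac14$-separated subset of $\B(21)$. So there are at most $m=m(n)$ of them. It follows that the balls $B_x(10)$, $x\in X$, form a locally finite family. It also follows that there is a partition
$$
X=X_1\cup\dots\cup X_m
$$
such that for each $k\ge1$ the balls $B_x(10)$, $x\in X_k$, are disjoint.

Let $t=1/(2m)$ and $\delta_m=1/10$. For $k=m-1,\dots,0$ define
$$
\epsilon_k=\tfrac14\delta_{k+1},\qquad \delta_k=\tfrac12\,\delta(n,\epsilon_k,t),
$$
where $\delta(n,\epsilon_k,t)<\epsilon_k$ comes from Lemma \ref{lemma-local}. These numbers depend only on $n$. For $0\le k\le m$ set
$$
Y_k=\bigcup_{x\in X_0\cup\dots\cup X_k}B_x\Big(2-\frac km\Big).
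$$

We construct diffeomorphisms $g_k$ and constants $A_k=A_k(n,K,A_0)$ such that $g_k$ is $\delta_k$-close, is $A_k$-regular on $Y_k$, and agrees with $g_0$ on $X_0$. Since $Y_m=M$, the map $g=g_m$ will prove the lemma. The map $g_0$ is given.

\vskip .3cm
Suppose that $g_k$ has been constructed, where $k<m$. Consider the open set
$$
Y'=\bigcup_{x\in X_0\cup\dots\cup X_k}B_x\Big(2-\frac{k+1}m\Big)\subset Y_k .
$$
Let $x\in X_{k+1}$ and put $Y=\B(7)\cap\phi_x^{-1}(Y')$. If a ball $B_z(2)$ meets $B_x(7)$, then $1.1\,t\,r(x)\le r(z)/m$. Hence $\phi_x(Y^t)\subset Y_k$, and so $[(g_k)_x]\le A_k$ on $Y^t$.

By (\ref{eq-chart}) we can apply Lemma \ref{lemma-local} to $(g_k)_x$, with the parameters $\epsilon_k$, $t$ and $A_k$. We obtain a diffeomorphism $W_x$ of $\R^n$ with $\disp(W_x)\le\epsilon_k$, equal to the identity on $Y$ and outside $\B(7)$, such that
\begin{equation}\label{eq-step}
[(g_k)_x\circ W_x]\le A'(n,K,\epsilon_k,t,A_k)\quad\text{on }\B(2).
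\end{equation}

Define $W=\phi_x\circ W_x\circ\phi_x^{-1}$ on $B_x(10)$ for each $x\in X_{k+1}$, and $W=\id$ elsewhere. These balls are disjoint and locally finite, so $W$ is a diffeomorphism of $M$. It is the identity on $Y'$, and $d(W(y),y)\le2\epsilon_k r(y)$ for all $y$. Let
$$
g_{k+1}=g_k\circ W .
$$
For every $y\in M$ we have
$$
d\big(f^{-1}(g_{k+1}(y)),y\big)\le\delta_k\, r(W(y))+2\epsilon_k r(y)\le4\epsilon_k r(y)=\delta_{k+1}r(y),
$$
so $g_{k+1}$ is $\delta_{k+1}$-close. It agrees with $g_k$ on the open set $Y'\supset X_0$, and is therefore $A_k$-regular there. By (\ref{eq-step}) and (\ref{eq-one-chart}) it is regular on each ball $B_x(2)$, $x\in X_{k+1}$, with a constant that depends only on $n$, $K$ and $A_k$. These balls and $Y'$ cover $Y_{k+1}$. This completes the induction.
\end{proof}

\subsection{The end of the proof}\label{sec-end}
Assume that $f$ is isotopic to a diffeomorphism. Lemma \ref{lemma-start}, with $Z=\emptyset$ and the gauge $\delta_0r$, gives a $\delta_0$-close diffeomorphism $g_0$. Apply Lemma \ref{lemma-main} with $X_0=\emptyset$ and $A_0=1$. We obtain a $\frac1{10}$-close diffeomorphism $g$ which is $A$-regular on $M$, where $A=A(n,K)$. By (\ref{eq-gauge}) we have $d(f(x),g(x))<\epsilon(x)$ for all $x$.

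The inequality $[g_x](0)\le A$ and Lemma \ref{lemma-charts}(1) give
\begin{equation}\label{eq-final}
|Dg(x)|\le2A\,\frac{\ell(x)}{r(x)},\qquad |Dg(x)^{-1}|\le2A\,\frac{r(x)}{\ell(x)},\qquad x\in M.
\end{equation}
Thus $g$ is $K'$-quasiconformal with $K'=(4A^2)^{n-1}$.

If $f$ is $L$-bi-Lipschitz, we may assume $K\le L^{2n-2}$, and we have $L^{-1}\le\ell(x)/r(x)\le L$. Then (\ref{eq-final}) shows that $g$ is $2AL$-bi-Lipschitz. Theorem \ref{thm-main} is proved.

\section{Proof of Theorem \ref{thm-sobolev}}
In this section $M=\Omega$ and $N=\Omega'$, so the charts $\phi_x$ and $\psi_x$ are similarities. We keep the gauge $r_0$ and the constants $\kappa$ and $\delta_0$ from Section 4. Let
$$
\mu(S)=|S|+|f(S)|=\int_S\big(1+|\det Df|\big),\qquad S\subset\Omega .
$$

\subsection{Good points and good balls}
Call $x\in\Omega$ a \emph{good point} if
\begin{itemize}
\item $f$ is differentiable at $x$ and $Df(x)$ is invertible,
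\item $x$ is a Lebesgue point of $|\det Df|$,
\item there is a $C^1$ map $G_x:\R^n\to\R^n$ such that the set $\{G_x=f\}$ has density one at $x$.
\end{itemize}
A map which is differentiable almost everywhere agrees with a $C^1$ map outside a set of arbitrarily small measure \cite[3.1.16]{federer}. So almost every point is good. At a good point we have $G_x(x)=f(x)$ and $DG_x(x)=Df(x)$. We let
$$
T_x(y)=f(x)+Df(x)(y-x).
$$

Given $0<\theta<1/(10n)$ and an open ball $E$ of radius $\rho$, we write $E(j)$ for the concentric closed ball of radius $(1-j\theta)\rho$.

\begin{lemma}\label{lemma-balls}
Let $x$ be a good point and let $0<\theta<1/(10n)$. Every ball $E$ with center $x$ and sufficiently small radius $\rho$ has the following properties.
\begin{enumerate}
\item There is a homeomorphism $P_E$ of $\R^n$, equal to the identity outside $E(1)$, such that $\disp(P_E)\le\delta_0\kappa\theta\rho/4$ and $f\circ P_E=T_x$ on $E(2)$.
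\item There is a $C^1$ diffeomorphism $V_E$ of $\R^n$, equal to the identity outside $E(4)$, such that $|DV_E-I|\le1/2$ and $T_x\circ V_E=G_x$ on $E(5)$.
\item $\mu\big(E\setminus(E(5)\cap\{G_x=f\})\big)\le6n\theta\,\mu(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $f^{-1}$ is differentiable at $f(x)$, with derivative $Df(x)^{-1}$. So the embedding $f^{-1}\circ T_x$ moves the points of $E$ by $o(\rho)$ as $\rho\to0$. Rescale $E$ to the unit ball and apply Theorem \ref{thm-ek} with $U=\B(1-\theta)$, $C=\overline{\B(1-2\theta)}$ and $Y=V=\emptyset$. This proves (1).

The map $T_x^{-1}\circ G_x-\id$ is $o(\rho)$ on $E$, and its derivative is $o(1)$ there. Let $\chi$ be a smooth cutoff function which equals $1$ on $E(5)$, is supported in $E(4)$, and satisfies $|D\chi|\le2/(\theta\rho)$. Then $V_E=\id+\chi\cdot(T_x^{-1}\circ G_x-\id)$ satisfies (2) for small $\rho$.

Finally, the left side of (3) divided by $\mu(E)$ tends to $1-(1-5\theta)^n\le5n\theta$ as $\rho\to0$.
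\end{proof}

\subsection{The choice of the scale}
Let $\Omega_1,\Omega_2,\dots$ be the open cubes of a Whitney decomposition of $\Omega$ (unit cubes if $\Omega=\R^n$). They are disjoint, relatively compact and locally finite in $\Omega$, and they cover almost all of it. Choose $\theta_l\in(0,1/(10n))$ so that
$$
6n\theta_l\,\mu(\Omega_l)<2^{-l-1}\eta .
$$
By Vitali's covering theorem we can find finitely many balls, with disjoint closures contained in $\Omega_l$, such that
\begin{itemize}
\item they satisfy the conclusions of Lemma \ref{lemma-balls} with $\theta=\theta_l$,
\item their diameters are less than $\inf_{\Omega_l}r_0$,
\item they cover $\Omega_l$ up to a set of $\mu$-measure less than $2^{-l-1}\eta$.
\end{itemize}
Let $\mathcal E$ be the locally finite family of all these balls. For $E\in\mathcal E$ we write $\theta_E,\rho_E,T_E,G_E$ for the corresponding data.

Choose a scale $r_1\le r_0$ such that $r_1\le\kappa\theta_E\rho_E$ on each $E\in\mathcal E$, and set
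$$
r(y)=\max\Big\{r_1(y),\ \kappa\dist\Big(y,\R^n\setminus\bigcup_{E\in\mathcal E}E\Big)\Big\}.
$$
This is a scale, it satisfies $r\le r_0$, and
\begin{equation}\label{eq-scale}
r(y)=\kappa\dist(y,\partial E)\ge\kappa\theta_E\rho_E,\qquad y\in E(1).
\end{equation}
Closeness and regularity now refer to this scale.

\subsection{A diffeomorphism that agrees with $f$ on a large set}
Let $P$ be the homeomorphism of $\Omega$ which equals $P_E$ on each $E\in\mathcal E$ and is the identity elsewhere. By (\ref{eq-scale}) we have $|P(y)-y|\le\delta_0r(y)/4$ for all $y$. Alexander's trick, applied in each ball, shows that $P$ is isotopic to the identity. So $f\circ P$ is isotopic to a diffeomorphism, and it is a local diffeomorphism near $Z=\bigcup_E E(3)$.

By Lemma \ref{lemma-start} there is a homeomorphism $k$, with $k=\id$ on $Z$ and $|k(y)-y|\le\delta_0r(y)/4$, such that
$$
g_0=f\circ P\circ k
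$$
is a diffeomorphism. It is $\delta_0$-close, and $g_0=T_E$ on each $E(3)$.

Let $X_0=\bigcup_E E(4)$. We claim that $g_0$ is $2\Lambda_0$-regular on $B_z(2)$ for every $z\in X_0$. If $z\in E(4)$, then $B_z(2)\subset E(3)$ by (\ref{eq-scale}). Suppose that $B_x(9)$ meets $B_z(2)$. Then $\phi_x^{-1}(B_z(2))$ is a round ball of radius greater than $1$ contained in $\B(14)$, and $(g_0)_x$ is affine on it. Take two points of this ball at distance $1$ from each other. By (\ref{eq-chart}) and (\ref{eq-compact}), their images under $(g_0)_x$ are at a distance between $\Lambda_0^{-1}$ and $\Lambda_0$. So the linear part of $(g_0)_x$ and its inverse have norm at most $\Lambda_0$, which proves the claim.

Lemma \ref{lemma-main} now gives a $\frac1{10}$-close diffeomorphism $\widehat g$ which is $A(n,K)$-regular on $\Omega$ and equals $T_E$ on each $E(4)$. As in Section \ref{sec-end}, it is quasiconformal with a constant that depends only on $n$ and $K$. If $f$ is $L$-bi-Lipschitz, then $\widehat g$ is bi-Lipschitz with a constant that depends only on $n$ and $L$.

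Let $V$ equal $V_E$ on each $E\in\mathcal E$ and the identity elsewhere, and set
$$
g=\widehat g\circ V .
$$
Since $V$ is a $2$-bi-Lipschitz $C^1$ diffeomorphism, $g$ is a $C^1$ diffeomorphism with bounds of the same kind. The map $f^{-1}\circ g$ sends each $E(4)$ into $E$, and it agrees with $f^{-1}\circ\widehat g$ outside $X_0$. So it moves each point $y$ by at most $r_0(y)$, and $|g-f|<\epsilon$ by (\ref{eq-gauge}).

Finally, $g=G_E$ on $E(5)$. By Lemma \ref{lemma-balls}(3), the set $S=\{g\ne f\}$ satisfies
$$
\mu(S)\le\sum_{l\ge1}\big(2^{-l-1}\eta+6n\theta_l\,\mu(\Omega_l)\big)<\eta .
$$
This proves statement (1).

\subsection{Convergence of the derivatives}
Let $g$ and $S$ be as above. Then $Dg=Df$ almost everywhere outside $S$. Since $f$ and $g$ are bijections onto $\Omega'$ that agree outside $S$, we also have $g(S)=f(S)$. Therefore
$$
\int_\Omega|Dg-Df|^n\le2^n\int_S\big(|Dg|^n+|Df|^n\big)\le2^n(K'+K)\,|f(S)| .
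$$
The inverse maps agree outside $f(S)$, and in the same way
$$
\int_{\Omega'}|D(g^{-1})-D(f^{-1})|^n\le2^n\big((K')^{n-1}+K^{n-1}\big)\,|S| .
$$
In the bi-Lipschitz case, the sum of the two integrals with exponent $p$ is at most $(L+L')^p\mu(S)$. As $\eta$ was arbitrary, statement (2) holds with a $C^1$ diffeomorphism $g$.

The $C^\infty$ diffeomorphisms are dense among the $C^1$ diffeomorphisms $\Omega\to\Omega'$ in the strong $C^1$ topology, and inversion is continuous in this topology (see \cite[Chapter 2]{hirsch}). A sufficiently close $C^\infty$ approximation of $g$ preserves the strict inequalities in (2), and at most doubles $K'$ and $L'$. Theorem \ref{thm-sobolev} is proved.

\section{Proof of the finiteness theorem}
It remains to prove Theorem \ref{thm-finite}. Fix $Q$, $s$ and $\epsilon$.

\subsection{The smooth structure attached to an embedding}
Let $\delta$ be the constant given by Theorem \ref{thm-ek} for
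$$
U=\B(5),\qquad C=\overline{\B(4)},\qquad Y=\overline{Q^{2s}},\qquad V=Q^{3s},
$$
and for $\epsilon/3$ in place of $\epsilon$. For each smooth embedding $p$ as in Theorem \ref{thm-finite}, choose a homeomorphism $P$ of $\R^n$ with $\disp(P)\le\epsilon/3$ such that $P=p$ on $\B(4)$, and $P=\id$ on $Q^{2s}$ and outside $\B(5)$. Then $P$ is a local diffeomorphism on the open set
$$
O=\B(4)\cup Q^{2s}\cup\{|x|>5\},
$$
which does not depend on $p$.

Using a fine triangulation of $\R^n$, choose a closed polyhedron $Z$ such that
\begin{equation}\label{eq-Z}
\B(3)\cup Q^s\cup\{|x|\ge6\}\subset Z\subset O .
\end{equation}
Let $\Sigma_p$ be the pullback of the standard smooth structure by $P$. It is standard on $O$, so $\Sigma_p\in\St(\R^n,Z)$.

\subsection{The definition of the classes}
If $n\le3$, we put all the embeddings $p$ in one class. If $n\ge5$, we put $p$ and $p'$ in the same class when $\Sigma_p$ and $\Sigma_{p'}$ are concordant rel $Z$.

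The complement of $Z$ is bounded, so $\R^n$ is obtained from $Z$ by attaching finitely many cells. The space $\TO$ is simply connected and has finite homotopy groups. By induction on the cells, there are only finitely many homotopy classes of maps $(\R^n,Z)\to(\TO,*)$. By Theorem \ref{thm-ks}(3), the number of classes is finite.

\subsection{The proof of Theorem \ref{thm-finite}}
Let $p$ and $p'$ be in the same class, and let $P$ and $P'$ be the corresponding homeomorphisms. By parts (1) and (2) of Theorem \ref{thm-ks} we have $\Sigma_{p'}\sim_Z\Sigma_p$. So there is a diffeomorphism
$$
k:(\R^n,\Sigma_{p'})\to(\R^n,\Sigma_p)
$$
with $k=\id$ on $Z$ and $\disp(k)\le\epsilon/3$. Set
$$
w=P\circ k\circ(P')^{-1}.
$$
By the definition of $\Sigma_p$ and $\Sigma_{p'}$, this is a diffeomorphism of the standard $\R^n$, and $\disp(w)\le\epsilon$. For $x\in Z$ we have $w(P'(x))=P(x)$. In view of (\ref{eq-Z}), this says that $w\circ p'=p$ on $\B(3)$, and that $w=\id$ on $Q^s$ and outside $\B(6)$. The proof is complete.

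\end{document}
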